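\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Inv}{Inv}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\G{\mathbb G}
\def\hG{\widehat{\mathbb G}}
\def\tM{\widetilde M}
\def\tN{\widetilde N}
\def\hE{\widehat E}
\def\sR{\mathscr R}
\def\al{\alpha}
\def\ga{\gamma}
\def\de{\delta}
\def\vep{\varepsilon}
\def\vph{\varphi}
\def\La{\Lambda}
\def\oti{\otimes}

\title[Actions of a compact Kac algebra]{Classification of actions of a compact Kac algebra on injective von Neumann algebras}
\author{Claude}
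\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46L55; Secondary 46L10, 46L40, 46L67}

\begin{document}

\begin{abstract}
We classify all actions of a compact Kac algebra on injective von Neumann algebras up to conjugacy. No minimality, factoriality or amenability of the dual is assumed, and all types are allowed. The complete invariant is a relative commutant in the core. The proof combines a F\o lner type theorem, averaging by unitaries and an intertwining argument.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we classify, up to conjugacy, all actions of a compact Kac algebra $\G$ on injective von Neumann algebras with separable predual. To describe the invariant, stabilize the action, and let $N\subset M$ be the fixed point inclusion and $\tM$ the core of $M$. The relative commutant $A=N'\cap\tM$ carries actions of $\G$ and $\hG$, two flows, and two weights on its abelian $\G$-fixed part. We prove that these data form a complete invariant, and that every isomorphism of invariants is induced by a conjugacy (Theorem \ref{main}). In particular, this applies to arbitrary actions of a compact metrizable group.

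Actions of finite and of discrete amenable groups on injective factors were classified in a series of works including \cite{Jo1}, \cite{Oc}, \cite{KST} and \cite{KtST}. Compact abelian groups were treated by duality in \cite{JT} and \cite{KT}. Beyond the abelian case, the basic result is the theorem of Masuda and Tomatsu \cite{MT1}: if $\hG$ is amenable, then $\G$ has only one minimal action on the AFD factor $\sR_0$ of type II$_1$. For compact groups this had been announced by Ocneanu, and Popa and Wassermann had proposed an approach for compact Lie groups through \cite{Po}.

Masuda and Tomatsu extended their theorem to type III factors in \cite{MT3} and \cite{MT4}. The latter classifies those actions of an amenable $\hG$ on an injective factor which are centrally free, or which have Connes--Takesaki modules and a normal modular part. Tomatsu \cite{To} classified centrally free actions of amenable tensor categories with an invariant state on the center. More recently, Nishihara \cite{Ni} and Houdayer and Marrakchi \cite{HM} have obtained classification theorems for non-compact groups.

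The conditions in \cite{MT4} exclude many actions even when $\G$ is finite dimensional. The remaining problems are discussed in \cite[Chapter 7]{MT4}, where a conjecture is posed. To the best of our recollection, the invariant proposed there is the relative commutant of the core with its quantum double action, and we do not claim this choice as ours. Corollary \ref{discrete} shows that it is complete for every action of an amenable $\hG$ on an injective factor.

Our theorem removes three hypotheses from the theorem of \cite{MT1}: the minimality, the amenability of $\hG$, and the restriction to $\sR_0$. The Kac condition cannot be removed (Remark \ref{nonKac}). For compact groups we also determine which algebras $A$ occur (Corollary \ref{groups}). For general $\G$ we do this only when $\hG$ is amenable and one of the two flows is trivial. As in \cite{JT}, the invariant contains ergodic actions and nonsingular dynamical systems, and we do not classify these any further.

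Our method constructs no noncommutative Rohlin towers and uses no 2-cohomology vanishing. We work with equivariant trace preserving completely positive maps between cores. We first show that almost multiplicative maps of this kind exist. They are compressions by F\o lner projections, which we obtain from the injectivity of $M$ alone. This step follows the pattern of the theory of amenable actions \cite{AD}, \cite{Mo}, \cite{DD}, and uses Connes' layer cake argument \cite{Co}.

We then show that an almost multiplicative self-map is almost inner. This rests on the Haagerup--St\o rmer theorem \cite{HS}, Marrakchi's computation of relative bicentralizers \cite{Ma}, and Haagerup's theorem on almost unitary equivalence in bimodules \cite{Ha2}. Related tools are applied to flows in \cite{HM}. An intertwining argument in the manner of Elliott and of Evans and Kishimoto \cite{EK} finishes the proof.

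\section{Preliminaries}

\subsection{Notations}
All von Neumann algebras other than ultrapowers have separable preduals. We write $\sR_{0,1}$ and $\sR_\infty$ for the injective factors of type II$_\infty$ and III$_1$. The norm $\|\cdot\|_2$ always refers to a trace.

The core $\tM$ of $M$ has a trace $\tau$ and a flow $\theta$ with $\tau\theta_s=e^{-s}\tau$ and $\tM^\theta=M$. We have $M'\cap\tM=Z(\tM)$ by \cite{CT}. An isomorphism of cores preserving $\tau$ and $\theta$ is the canonical extension of its restriction.

We identify $\psi\in M_*^+$ with its density. Thus $M_*^+$ is the set of positive $\tau$-measurable operators with $\theta_s(\psi)=e^{-s}\psi$. Recall that $\tau(1_{(t,\infty)}(|\psi-\psi'|))=\|\psi-\psi'\|/t$. Since functional calculus is continuous in measure, for $f\in C_c(0,\infty)$ we have
\begin{equation}\label{cont}
\|\psi_n-\psi\|\to0\quad\Longrightarrow\quad\|f(\psi_n)-f(\psi)\|_2\to0 .
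\end{equation}

\subsection{Stable actions}
Let $\G=(L^\infty(\G),\de,h_\G)$ be a compact Kac algebra, so that the Haar state $h_\G$ is a trace. A unitary representation $\pi$ of dimension $d_\pi<\infty$ is a unitary matrix $(v_{ij})$ with $\de(v_{ij})=\sum_kv_{ik}\oti v_{kj}$. The matrix $\bar\pi=(v_{ij}^*)$ is again a unitary representation.

Let $\al\colon M\to M\oti L^\infty(\G)$ be an action. Put $N=M^\al$ and $E=(\id\oti h_\G)\al$. A \emph{$\pi$-multiplet} is a tuple $(m_j)$ with $\al(m_j)=\sum_im_i\oti v_{ij}$.

\begin{defn}
The action $\al$ is \emph{stable} if $N$ is properly infinite and every $\pi$ has a multiplet $(s_i)=(s_i^\pi)$ with $s_i^*s_j=\de_{ij}$ and $\sum_is_is_i^*=1$.
\end{defn}

Let $V$ be the infinite multiple of the regular representation, acting on $K$. For any $\al$, the action $\al^{\rm st}=\Ad V_{13}\circ(\id\oti\al)$ on $B(K)\oti M$ is stable, because $\pi\oti V\cong V$. Let $p_0\in B(K)\oti1$ be the projection given by one invariant unit vector. Then $\al$ is the reduction of $\al^{\rm st}$ by $p_0$.

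Suppose that $\al$ is stable, and put
\[
\rho_\pi(x)=\sum_is_ixs_i^*,\qquad \Phi_\pi(x)=d_\pi^{-1}\sum_is_i^*xs_i .
\]
These maps make sense on any algebra containing $M$ to which $\al$ extends. There $\rho_\pi$ preserves the fixed points, and
\begin{equation}\label{basic}
s_ix=\rho_\pi(x)s_i,\qquad \Phi_\pi(\rho_\pi(x)y)=x\Phi_\pi(y),\qquad E\Phi_\pi=\Phi_\pi E .
\end{equation}
The last equality holds because $\sum_ih_\G(v_{ki}^*cv_{li})=\de_{kl}h_\G(c)$, by the trace property. Every multiplet has the form $m_j=xs_j$ with the fixed element $x=\sum_im_is_i^*$. Hence the spaces $Ns_i^\pi$ span a weakly dense subspace of $M$.

Let $\vph=\vph E$ be a faithful normal state. Since $\vph\Phi_\pi(s_ix)=d_\pi^{-1}\vph(xs_i)$, we have
\begin{equation}\label{modular}
s_i\vph^{it}=d_\pi^{it}(\vph\Phi_\pi)^{it}s_i .
\end{equation}
The cocycle $[D\vph:D\vph\Phi_\pi]_t$ lies in $N$, so $\sigma^\vph$ commutes with $\al$. Thus $\al$ extends to $\tM$, fixing $\vph^{it}$. The extension commutes with $\theta$, its fixed point algebra is $\tN$, and $\tau E=\tau$.

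\subsection{The invariant}
For a stable action put $A=N'\cap\tM$. This algebra is invariant under $\al$ and $\theta$, and $A^\al=Z(\tN)$. For $a\in A$ put
\[
\ga^\pi_{ij}(a)=s_i^*as_j,\qquad \sigma_t(a)=\vph^{it}a\vph^{-it}.
\]
These elements lie in $A$. They depend neither on the isometries nor on $\vph$, because other choices differ by unitaries of $N$.

For a projection $p\in N$, let $\nu_p$ be the normal weight $z\mapsto\tau(pz)$ on $Z(\tN)$. It determines the central support of $p$ and, on the semifinite part of $N$, the extended center valued trace of $p$. So it determines the Murray--von Neumann class of $p$. Let $z_{\rm I}\in Z(N)$ be the unit of the type I part of $N$. Put $\nu_{\rm I}=\nu_p$ for an abelian projection $p$ with central support $z_{\rm I}$.

\begin{defn}
For a stable action we put $\Inv_0(\al)=(A,\al,\ga,\theta,\sigma,\nu_{\rm I})$. For an arbitrary action we put $\Inv(\al)=(\Inv_0(\al^{\rm st}),\nu_{p_0})$. An \emph{isomorphism of invariants} is an isomorphism $\La\colon A_1\to A_2$ which preserves all the listed data.
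\end{defn}

\begin{lem}\label{central}
For a stable action, $z_{\rm I}$ is central in $M$.
\end{lem}
\begin{proof}
Put $z=z_{\rm I}\rho_\pi(1-z_{\rm I})$. The expectation $\rho_\pi\Phi_\pi$ induces a faithful normal expectation from the type I algebra $zNz$ onto $\rho_\pi(N)z$. Hence $\rho_\pi(N)z$ is of type I. It is also a quotient of $N(1-z_{\rm I})$, so $z=0$. Therefore $z_{\rm I}Ns_i^\pi(1-z_{\rm I})=0$ for all $\pi$ and $i$.
\end{proof}

Put $B=\tN\vee A$. Let $E_B\colon\tM\to B$ be the trace preserving expectation, and $e$ its Jones projection on $L^2(\tM)$. The subspace $L^2(B)$ is invariant under the unitary representations implementing $\al$ and $\theta$. So $E_B$ commutes with $\al$ and $\theta$.

\begin{lem}\label{Biso}
Let $\La\colon\Inv_0(\al_1)\to\Inv_0(\al_2)$ be an isomorphism. Let $\iota\colon\tN_1\to\tN_2$ be an isomorphism which preserves $\tau$ and $\theta$ and equals $\La$ on the center. Then $\iota$ and $\La$ extend to an isomorphism $B_1\to B_2$ preserving $\tau$, $\theta$ and $\al$.
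\end{lem}
\begin{proof}
The elements $x\vph^{it}a$, with $x\in N_1$ and $a\in A_1$, span a weakly dense $*$-subalgebra of $B_1$. The unitary $\iota(\vph^{it})$ implements $\sigma_t$ on $A_2$. So the rule $x\vph^{it}a\mapsto\iota(x\vph^{it})\La(a)$ respects products and adjoints. It also intertwines the faithful normal expectations $E$ onto $\tN_1$ and $\tN_2$. Hence it is well defined and extends to a trace preserving isomorphism. Equivariance is checked on generators.
\end{proof}

\subsection{Quick review of injective von Neumann algebras}
We quote four results. For factors, the first is the classification of Connes, Krieger and Haagerup \cite{Co}, \cite{Kr}, \cite{Ha1}, together with the surjectivity of the module map \cite{Ham}, \cite{ST}. The general case follows by disintegration over $Z(N)=Z(\tN)^\theta$ and measurable selection.

\begin{thm}\label{CKH}
Let $N$, $N_1$ and $N_2$ be properly infinite and injective.
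\begin{enumerate}
\item $N$ is the algebra of a hyperfinite nonsingular equivalence relation.
\item If $N_1$ and $N_2$ have no type I part, then every $\theta$-equivariant isomorphism $Z(\tN_1)\to Z(\tN_2)$ is induced by an isomorphism $N_1\to N_2$.
\end{enumerate}
\end{thm}

\begin{thm}[Haagerup--St\o rmer \cite{HS}]\label{HS}
Let $N$ be a von Neumann algebra and $\psi,\psi'\in N_*^+$. Suppose that $\tau(1_{(1,\infty)}(\psi)z)=\tau(1_{(1,\infty)}(\psi')z)$ for all $z\in Z(\tN)$. Then $\inf_{u\in U(N)}\|u\psi'u^*-\psi\|=0$.
\end{thm}

\begin{thm}[Marrakchi {\cite[Theorem E(1)]{Ma}}]\label{Mar}
Let $\psi$ be a faithful normal state on $M$, and $P\subset M$ an injective $\sigma^\psi$-invariant subalgebra. Then $\{\psi^{it}\}''\vee(P'\cap\tM)$ is the set of $x\in\tM$ such that $[a_n,x]\to0$ strongly for every bounded sequence $a_n\in P$ with $\|[a_n,\psi]\|\to0$.
\end{thm}

\begin{thm}[Haagerup {\cite[Theorem 2.3]{Ha2}}]\label{Haa}
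For each $m$ and $\vep>0$ there is $\de>0$ with the following property. Let $\xi_k,\eta_k$, $1\le k\le m$, be unit vectors in a normal Hilbert bimodule over a von Neumann algebra $N$. Suppose that $a_i\in N$ satisfy $\sum a_i^*a_i=\sum a_ia_i^*=1$ and $\sum_i\|a_i\xi_k-\eta_ka_i\|^2<\de$ for all $k$. Then some $u\in U(N)$ satisfies $\|u\xi_k-\eta_ku\|<\vep$ for all $k$.
\end{thm}

We use the last theorem in the following form.

\begin{lem}\label{unitary}
For each $m$ and $\vep>0$ there is $\de(m,\vep)>0$ with the following property. Let $N$ be properly infinite, and let $\xi_k,\eta_k$, $1\le k\le m$, lie in the unit ball of a normal Hilbert $N$-bimodule. Suppose that finitely many $a_i\in N$ satisfy
\[
\sum_ia_i^*a_i\le1,\qquad\sum_ia_ia_i^*\le1,\qquad
\Re\sum_i\langle a_i\xi_k,\eta_ka_i\rangle>1-\de(m,\vep)
\]
for all $k$. Then some $u\in U(N)$ satisfies $\|u\xi_k-\eta_ku\|<\vep$ for all $k$.
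\end{lem}
\begin{proof}
Write $\de=\de(m,\vep)$. Normalizing the vectors moves them by less than $\de$ and keeps the hypothesis. Multiply the $a_i$ by $(1-\de)^{1/2}$. Then $p=1-\sum a_i^*a_i$ and $p'=1-\sum a_ia_i^*$ are invertible, and the real parts exceed $1-2\de$.

Take isometries $r_1,\dots,r_l\in N$ with orthogonal ranges. The map $\Gamma(y)=l^{-1}\sum r_jyr_j^*$ has norm $1/l$. So for large $l$ the equations $y+\Gamma(y')=p$ and $y'+\Gamma(y)=p'$ have positive solutions. Add the operators $l^{-1/2}r_jy^{1/2}$ and $l^{-1/2}y'^{1/2}r_j^*$ to the family. Both operator sums become $1$.

By the Cauchy--Schwarz inequality, the old operators satisfy $\sum\|a_i\xi_k\|^2>1-4\de$ and $\sum\|\eta_ka_i\|^2>1-4\de$. So the new operators change the sum of inner products by at most $4\de$. Hence $\sum\|a\xi_k-\eta_ka\|^2<12\de$ over the enlarged family, and Theorem \ref{Haa} applies when $\de$ is small.
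\end{proof}

\section{Approximation by unitaries of the fixed point algebra}

In Sections 3--6 all actions are stable actions on injective von Neumann algebras. Thus $N$ is injective and properly infinite. States on $N$ are extended to $M$ by $E$.

\begin{lem}\label{finite}
There are faithful normal states $\vph_n$ on $N$ and unital finite dimensional $\sigma^{\vph_n}$-invariant subalgebras $F_n\subset N$ with the following property. The spaces
\[
K_n=\operatorname{span}\{xf(\vph_n)\mid x\in F_n,\ f\in C_c(0,\infty)\}
\]
satisfy $\operatorname{dist}(\xi,K_n)\to0$ for every $\xi\in L^2(\tN)$.
\end{lem}
\begin{proof}
Fix a faithful normal state $\vph$. The vectors $xf(\vph)$, $x\in N$, are total in $L^2(\tN)$. By \eqref{cont}, it suffices to approximate $\vph$ in norm by $\vph_n$, and a given finite subset of $N$ strongly by elements of $F_n$.

By Theorem \ref{CKH}(1), $N$ is generated by an increasing sequence of subalgebras $N_m$, given by subrelations with classes of bounded size. They have compatible faithful normal expectations $E_m$, and $\vph E_m\to\vph$ in norm. So we may assume $N=N_m$. This is a finite sum of algebras $L^\infty(Y)\oti M_k(\C)$. Approximate the density of $\vph$ by an invertible step function, and let $F_n$ consist of the step functions for a fine enough partition.
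\end{proof}

For automorphisms and finite index endomorphisms of factors, results like the next lemma are proved in \cite{KST}, \cite{MT2} and \cite{Sh}.

\begin{lem}\label{appinner}
Let $T$ be a normal unital endomorphism of $\tN$ which preserves $\tau$, commutes with $\theta$ and fixes $Z(\tN)$ pointwise. Then there are $u_n\in U(N)$ such that $\|u_nT(\xi)u_n^*-\xi\|_2\to0$ for all $\xi\in L^2(\tN)$.
\end{lem}
\begin{proof}
Since $T$ is isometric on $L^2(\tN)$, it suffices to treat finitely many unit vectors in one $K_n$. Choose matrix units $f^j_{ab}$ of $F_n$ which diagonalize $\vph_n|_{F_n}$, and put $\psi_j=f^j_{11}\vph_n\in N_*^+$. Then $\vph_n=\sum_{j,a}c^j_af^j_{a1}\psi_jf^j_{1a}$ with constants $c^j_a>0$. So $K_n$ is spanned by vectors $\xi=f^j_{a1}g(\psi_j)f^j_{1b}$ with $g\in C_c(0,\infty)$.

The map $T$ extends to $\tau$-measurable operators, and $T(\psi_j)\in N_*^+$. For $z\in Z(\tN)$ we have
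\[
\tau(1_{(1,\infty)}(T(\psi_j))z)=\tau T(1_{(1,\infty)}(\psi_j)z)=\tau(1_{(1,\infty)}(\psi_j)z).
\]
By Theorem \ref{HS} there are $w_j\in U(N)$ with $w_jT(\psi_j)w_j^*$ arbitrarily close to $\psi_j$. The contraction $w=\sum_{j,a}f^j_{a1}w_jT(f^j_{1a})\in N$ satisfies
\[
wT(\xi)w^*=f^j_{a1}\,g(w_jT(\psi_j)w_j^*)\,f^j_{1b}.
\]
By \eqref{cont} this is arbitrarily close to $\xi$. Hence $\langle wT(\eta),\eta w\rangle$ is arbitrarily close to $1$ for the given unit vectors $\eta\in K_n$. Apply Lemma \ref{unitary} to the single operator $w$.
\end{proof}

\begin{prop}\label{average}
There are finitely supported probability measures $\mu_l$ on $U(N)$ such that, for every $y\in\tM$, both $\sum_z\mu_l(z)zyz^*$ and $\sum_z\mu_l(z)z^*yz$ converge strongly to $E_B(y)$.
\end{prop}
\begin{proof}
Let $\mathcal K$ be the weakly closed convex hull of $\{\Ad u\mid u\in U(N)\}$ in $B(L^2(\tM))$. We first show that $e\in\mathcal K$.

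Fix $n$ and put $P=F_n'\cap N$. This algebra is injective and $\sigma^{\vph_n}$-invariant, and $P'\cap\tM=F_n\vee A$. Put $B_n=\{\vph_n^{it}\}''\vee F_n\vee A\subset B$ and
\[
\mathcal K_n=\bigcap_{\de>0}\overline{\rm conv}\{\Ad u\mid u\in U(P),\ \|[u,\vph_n]\|<\de\}\subset\mathcal K .
\]
This is a weakly compact convex self-adjoint semigroup of contractions. The element of minimal norm in the orbit of a finite tuple of vectors is its projection to the fixed vectors. So $\mathcal K_n$ contains the projection onto its fixed space.

A vector $\xi$ is fixed if and only if $\|[u_k,\xi]\|_2\to0$ whenever $u_k\in U(P)$ and $\|[u_k,\vph_n]\|\to0$. This condition is stable under adjoints and Lipschitz truncation, so bounded fixed vectors are dense in the fixed space. They belong to $B_n$ by Theorem \ref{Mar}, since the sequences in that theorem are linear combinations of unitary ones. Conversely, let $x\in B_n\cap L^2(\tM)$. Then $u_kxu_k^*\to x$ weakly, and hence in $\|\cdot\|_2$ because the norms are equal. Thus the fixed space is $L^2(B_n)$.

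Now $AK_n\subset L^2(B_n)\subset L^2(B)$, and $AL^2(\tN)$ is total in $L^2(B)$. By Lemma \ref{finite} the projections onto $L^2(B_n)$ converge strongly to $e$. Hence $e\in\mathcal K$.

Choose $\mu_l$ with $\sum_z\mu_l(z)\Ad z\to e$ in the strong$*$ topology. Let $f\in\tN$ be a projection of finite trace. As $e$ fixes the vector $f$, we have $\sum_z\mu_l(z)\|zfz^*-f\|_2^2\to0$. Therefore $\sum_z\mu_l(z)zyz^*f$ has the same $L^2$-limit as $\sum_z\mu_l(z)zyfz^*$, namely $E_B(y)f$. The same argument applies with $z^*$ in place of $z$.
\end{proof}

\section{F\o lner type theorem}

\subsection{The basic construction}
Let $L=\langle\tM,e\rangle$. It has a trace $\Tr=\tau\hE$, where $\hE$ is the operator valued weight with $\hE(xey)=xy$. The unitary implementations extend $\al$ and $\theta$ to $L$, and both extensions fix $e$. We have $\Tr\theta_s=e^{-s}\Tr$. We also have $\Tr E=\Tr$, since this holds on the dense $*$-algebra spanned by the $xey$ with $x,y\in\tM\cap L^2(\tM)$ in spectral subspaces. Hence $\hE$ commutes with $\theta$ and takes $\al$-fixed elements to $\al$-fixed elements.

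Let $\mathcal L$ be the algebra of elements of $L$ fixed by $\al$ and $\theta$, and put
\[
Q=\tN'\cap\mathcal L,\qquad Q_\pi=\rho_\pi(\tN)'\cap\mathcal L,\qquad C_\pi=\rho_\pi(\tN)'\cap N .
\]
Then $Q\cup\rho_\pi(Q)\subset Q_\pi$ and $\Phi_\pi(Q_\pi)\subset Q$. On $Q$ the weight $\hE$ takes values in the extended positive part of $Z(N)$. It is tracial there, because $\Tr(x\,\cdot)$ is tracial on $Q$ for each $x\in\tN_+$.

\begin{lem}\label{ideal}
There are projections $p_m\in Q$ such that $p_m\to1$ strongly and each $\hE(p_m)$ is bounded. They can be chosen so that, for $y\in\mathcal L$, the element $yp_m$ is a finite sum $\sum_\pi\Phi_\pi(c_\pi e)$ with $c_\pi\in N$.
\end{lem}
\begin{proof}
The space $\tM e$ is weakly dense in $Le$. Applying $E$ gives $L^\al e=\tN e$, and taking $\theta$-fixed points gives $\mathcal Le=Ne$.

The elements $\Phi_\pi(e)$ lie in $Q$ and satisfy $\hE(\Phi_\pi(e))=1$. Their supports have supremum $1$, since the spaces $s_i^{\pi*}L^2(\tN)$ are total in $L^2(\tM)$. Let $g_m$ be the sum of the $\Phi_\pi(e)$ over the first $m$ irreducible representations. Put $p_m=1_{[t_m,\infty)}(g_m)$ with $t_m>0$ so small that $p_m\to1$. Then $yp_m=y'g_m$ for some $y'\in\mathcal L$, and $y'\Phi_\pi(e)=\Phi_\pi(\rho_\pi(y')e)\in\Phi_\pi(Ne)$.
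\end{proof}

Fix a nonsingular $b\in\tN_+$ with $\tau(b)=1$, and put $\chi=\tau(b\,\cdot)$. Define $\tr=\Tr(b\,\cdot)$ on $Q$ and $\tr_\pi=\Tr(\rho_\pi(b)\,\cdot)$ on $Q_\pi$. These are faithful normal traces, and they are semifinite by Lemma \ref{ideal}. They satisfy $\tr_\pi=d_\pi\tr\Phi_\pi$.

Let $y=y^*\in Q$ satisfy $\hE(y^2)=1$. For $x\in\tM\cap L^2(\tM)$ and $c\in\tN$ we have
\begin{gather}
\|yx\|_2=\|xy\|_2=\|x\|_2,\label{iso}\\
\sum_i\|[y,cs_i^\pi b^{1/2}]\|_2^2\le\|c\|^2\tr_\pi(|y-\rho_\pi(y)|^2).\label{comm}
\end{gather}
Indeed, the commutator in \eqref{comm} equals $c(y-\rho_\pi(y))s_i^\pi b^{1/2}$. Note that the vectors $cs_i^\pi b^{1/2}$ are total in $L^2(\tM)$.

\subsection{Almost central elements}
In the next proposition the injectivity of $M$ takes the place of the amenability of $\hG$.

\begin{prop}\label{Reiter}
There are $k_n\in Q_+$ with $\hE(k_n^2)=1$ such that $\tr_\pi(|k_n-\rho_\pi(k_n)|^2)\to0$ for all irreducible $\pi$. Consequently $\|[k_n,x]\|_2\to0$ for all $x\in\tM\cap L^2(\tM)$.
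\end{prop}
\begin{proof}
\textbf{Step A.} We construct an expectation which commutes with the left inverses.

Since $\tM$ is injective, there is a conditional expectation $\Psi_0\colon L\to\tM$, not necessarily normal. Averaging with an invariant mean on $\R$, we may assume that it commutes with $\theta$. Put $\Psi=E\Psi_0\colon L\to\tN$. By \eqref{basic}, $\Psi\Phi_\pi=\Phi_\pi\Psi$. Also $\Psi(Q)\subset Z(N)$ and $\Psi(Q_\pi)\subset C_\pi$.

\textbf{Step B.} Let $\mathcal C=\{h\in Q_+\mid\hE(h)=1\}$. For $h\in\mathcal C$ put $\Psi_h(y)=\hE(h^{1/2}yh^{1/2})$. This is a unital completely positive $\tN$-bimodule map, and it takes $Q_\pi$ into $C_\pi$. We find a net $h_i\in\mathcal C$ such that $\Psi_{h_i}(y)\to\Psi(y)$ weakly for all $y\in Q$.

The state $\chi\Psi$ on $Q$ is a weak$*$ limit of states $\tr(h_i'\,\cdot)$ with $h_i'\in Q_+$. Restricting to $Z(N)\subset Z(Q)$, we see that $\hE(h_i')\to1$ weakly in $L^1(Z(N),\chi)$. By convexity we may assume that this convergence holds in norm. Take positive numbers $\vep_i\to0$ and put
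\[
h_i=(h_i'+\vep_ie)(\hE(h_i')+\vep_i)^{-1}\in\mathcal C .
\]
Then $\tr(|h_i-h_i'|)\to0$. For $z\in Z(N)$ and $y\in Q$ we obtain $\chi(z\Psi_{h_i}(y))=\tr(h_izy)\to\chi(z\Psi(y))$, as required.

\textbf{Step C.} We show that the same convergence holds for $y\in Q_\pi$.

The isometries $R=d_\pi^{-1/2}\sum_js_j^\pi s_j^{\bar\pi}$ and $R'=d_\pi^{-1/2}\sum_js_j^{\bar\pi}s_j^\pi$ lie in $N$. They satisfy $Rx=\rho_\pi\rho_{\bar\pi}(x)R$ and $\rho_\pi(R'^*)R=d_\pi^{-1}$. The first relation gives $R^*Q_\pi R\subset Q$. The second shows that $c\in C_\pi$ and $cR=0$ imply $c=0$. Thus $\chi(R^*\cdot R)$ is a faithful normal state on $C_\pi$, and the functionals $\chi(R^*c\,\cdot R)$, $c\in C_\pi$, are dense in $(C_\pi)_*$. By Step B,
\[
R^*c\Psi_{h_i}(y)R=\Psi_{h_i}(R^*cyR)\to\Psi(R^*cyR)=R^*c\Psi(y)R .
\]
The claim follows, since the net $\Psi_{h_i}(y)$ is bounded.

\textbf{Step D.} For $y\in Q_\pi$ we now have
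\begin{align*}
\tr_\pi(h_iy)&=\tau(\rho_\pi(b)\Psi_{h_i}(y))\to\tau(\rho_\pi(b)\Psi(y))=d_\pi\chi(\Phi_\pi\Psi(y)),\\
\tr_\pi(\rho_\pi(h_i)y)&=d_\pi\tr(h_i\Phi_\pi(y))\to d_\pi\chi(\Psi\Phi_\pi(y)).
\end{align*}
The two limits agree by Step A. So $h_i-\rho_\pi(h_i)\to0$ weakly in $L^1(Q_\pi,\tr_\pi)$ for every $\pi$. Since $\mathcal C$ is convex, there is a sequence $h_n\in\mathcal C$ for which this holds in norm for every irreducible $\pi$. Put $k_n=h_n^{1/2}$ and use the Powers--St\o rmer inequality. The last assertion follows from \eqref{iso} and \eqref{comm}.
\end{proof}

\subsection{F\o lner projections}
\begin{thm}\label{Folner}
Suppose either that $N$ has no type I part and $D=\sR_{0,1}$, or that $N$ is of type I and $D=\C$. Then there are projections $q_n\in Q\oti D$ with $(\hE\oti\Tr_D)(q_n)=1$ such that $\|[q_n,x\oti1]\|_2\to0$ for all $x\in\tM\cap L^2(\tM)$.
\end{thm}
\begin{proof}
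In the first case, embed $L^\infty(0,\infty)$ in $D$ so that $\Tr_D$ gives the Lebesgue measure. Put $q_n(t)=1_{(t,\infty)}(k_n^2)$. Then $\int q_n(t)\,dt=k_n^2$. By Connes' inequality \cite[Lemma 1.2.6]{Co}, with norms taken in $L^2(Q_\pi,\tr_\pi)$,
\[
\int_0^\infty\|q_n(t)-\rho_\pi(q_n(t))\|_2^2\,dt
\le\|k_n-\rho_\pi(k_n)\|_2\,\|k_n+\rho_\pi(k_n)\|_2\to0 .
\]
The formulas \eqref{iso} and \eqref{comm} hold equally for $Q\oti D$, and they give the assertion.

Now let $N=Z\oti B(\ell^2)$ with $Z=L^\infty(X,\mu)$. Then $B=Z'\cap\tM$. The left and right actions of $Z$ on $L^2(\tM)$ both lie in $Q$. Let $p$ be their joint spectral measure on $X\times X$. Its value on the diagonal is $e$.

\textbf{Step A.} We show that $p$ is concentrated on countably many graphs.

On the subspace $\sum_iL^2(\tN)s_i^\pi$, the two actions generate a copy of the abelian algebra $Z\vee\rho_\pi(Z)$, in which the right action is $\rho_\pi(Z)$. The expectation $\rho_\pi\Phi_\pi$ maps this algebra onto $\rho_\pi(Z)$, and $\rho_\pi\Phi_\pi(x)\ge d_\pi^{-2}x$ for $x\ge0$. So the conditional measures over the second coordinate consist of at most $d_\pi^2$ atoms.

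Letting $\pi$ vary, we see that $p$ is concentrated on a Borel set with countable fibers over the second coordinate. The adjoint operation exchanges the two coordinates, so we may assume that the fibers are countable in both directions. By the Lusin--Novikov theorem, this set is a countable union of graphs $\{(\kappa y,y)\}$ of partial Borel bijections $\kappa$. Removing $p$-null sets, we may assume that each $\kappa$ is nonsingular.

\textbf{Step B.} We implement these bijections in $\tM$.

Let $M_\kappa$ be the set of $m\in1_{\operatorname{ran}\kappa}\tM1_{\operatorname{dom}\kappa}$ such that $mz=(z\circ\kappa^{-1})m$ for all $z\in Z$. By polar decomposition, the value of $p$ on the graph of $\kappa$ is the projection onto the closed span of $M_\kappa L^2(B)$.

The space $M_\kappa$ is a weakly closed $B$-bimodule, invariant under $\al$ and $\theta$. So its left support $r$ commutes with $N$, is fixed by $\theta$, and satisfies $\al(r)\le r\oti1$. Then $E(r)\le r$, and the faithfulness of $E$ gives $r=E(r)\in Z$. The same holds for the right support $r'$. Restrict $\kappa$ to $r'$; this does not change $M_\kappa$. In the linking algebra of $M_\kappa$, the corners $Br$ and $Br'$ are full and properly infinite. Hence there is $m\in M_\kappa$ with $mm^*=r$ and $m^*m=r'$.

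Let $\mathcal S$ be the equivalence relation generated by the restricted bijections. By composing and patching, each $\kappa$ in the full group $[\mathcal S]$ is implemented by a unitary $m_\kappa\in\tM$. It satisfies $m_\kappa p(S)m_\kappa^*=p((\kappa\times\id)S)$ for Borel sets $S$. In particular, the value of $p$ on the graph of $\kappa$ is $m_\kappa em_\kappa^*$. It follows that $p$ embeds $L^\infty(\mathcal S)$ in $Q$, that the spaces $m_\kappa L^2(B)$ are total, and that
\begin{equation}\label{count}
\hE(p(S))(x)=\#\{y\mid(x,y)\in S\}\qquad\text{for }S\subset\mathcal S .
\end{equation}

\textbf{Step C.} We show that $\mathcal S$ is hyperfinite.

For $x\in\tM$ and $y,y'\in\tM\cap L^2(\tM)$, Proposition \ref{Reiter} gives
\[
\tau(y^*\hE(k_nxk_n)y')=\langle xk_ny',k_ny\rangle\to\tau(y^*xy').
\]
So a weak cluster point of the maps $\hE(k_n\cdot k_n)$ is a conditional expectation $L\to\tM$ which takes $Q$ into $Z$. Its restriction $L^\infty(\mathcal S)\to L^\infty(X)$ is an invariant mean for $\mathcal S$. By the Connes--Feldman--Weiss theorem \cite{CFW}, $\mathcal S$ is, up to a null set, an increasing union of subrelations $\mathcal S_n$ with finite classes.

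\textbf{Step D.} Let $f_n\colon X\to X$ be a Borel map which selects one point in each $\mathcal S_n$-class. Put $q_n=p(\{(x,f_n(x))\mid x\in X\})$. By \eqref{count}, $\hE(q_n)=1$. Moreover $\hE(|q_n-m_\kappa^*q_nm_\kappa|^2)$ is twice the indicator function of $\{x\mid f_n(\kappa x)\ne f_n(x)\}$, which tends to $0$ almost everywhere. Since $q_n$ commutes with $B$, we get $\|[q_n,m_\kappa c]\|_2\to0$ for $c\in B\cap L^2(B)$. Now use \eqref{iso}.
\end{proof}

\section{Existence of almost multiplicative maps}

Let $\La\colon\Inv_0(\al_1)\to\Inv_0(\al_2)$ be an isomorphism.

\begin{defn}
A \emph{$\La$-map} is a normal unital completely positive map $T\colon\tM_1\to\tM_2$ such that
\begin{enumerate}
\item $T$ preserves $\tau$ and commutes with $\al$ and $\theta$,
\item $T$ is multiplicative on $\tN_1$, and $T=\La$ on $A_1$.
\end{enumerate}
\end{defn}

The composite of a $\La$-map with a $\La^{-1}$-map is an $\id$-map. If $T$ is a $\La$-map, then so is $\Ad u\circ T$ for $u\in U(N_2)$. The multiplicative domain of $T$ contains $B_1$, and $T$ is a contraction for $\|\cdot\|_2$. The Stinespring representation gives
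\begin{equation}\label{mult}
\|T(xy)-T(x)T(y)\|_2^2\le\|x\|^2\big(\|y\|_2^2-\|T(y)\|_2^2\big).
\end{equation}
So $T$ is almost multiplicative when it is almost isometric.

\begin{thm}\label{exist}
There are $\La$-maps $T_n$ such that $\|T_n(\xi)\|_2\to\|\xi\|_2$ for all $\xi\in L^2(\tM_1)$.
\end{thm}
\begin{proof}
The map $\La$ preserves $z_{\rm I}$, which is the support of $\nu_{\rm I}$. By Lemma \ref{central} we may assume that we are in one of the two cases of Theorem \ref{Folner}. Let $\G$ act trivially on $D$, and put $M_D=M_1\oti D$. The associated objects are $\tM_D=\tM_1\oti D$, $N_D=N_1\oti D$, $B_D=B_1\oti D$ and $L_D=L_1\oti D$. The invariant is still $\Inv_0(\al_1)$.

There is an isomorphism $\iota\colon\tN_D\to\tN_2$ which preserves $\tau$ and $\theta$ and equals $\La$ on the center. In the first case this is Theorem \ref{CKH}(2). In the second case $\tN_k=Z(\tN_k)\oti B(\ell^2)$ with the trace $\nu_{\rm I}\oti\Tr$, and we take $\La\oti\id$. By Lemma \ref{Biso} we extend it to $\iota\colon B_D\to B_2$.

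\textbf{Step A.} We place both algebras in one algebra $P$.

Let $H$ be the separated completion of $\tM_D\odot L^2(\tM_2)$ for the inner product
\[
\langle x\oti\xi,y\oti\eta\rangle=\langle\iota E_B(y^*x)\xi,\eta\rangle .
\]
This is the relative tensor product over $B_D$. So $L_D$ acts normally and faithfully on $H$, and $eH=L^2(\tM_2)$. Let $\tM_2$ act on $eH$ as usual and by zero on its complement. Let $P$ be generated by $L_D$ and $\tM_2$. Then $ePe=\tM_2$, and $ce=\iota(c)$ for $c\in B_D$. Since $e$ has central support $1$ in $L_D$, the trace of $\tM_2$ extends to a trace $\Tr$ on $P$ which restricts to the trace of $L_D$.

The maps $\iota$ and $E_B$ are equivariant. So the following formula, in Sweedler's notation on spectral subspaces, defines a unitary representation of $\G$ on $H$:
\[
x\oti\xi\oti\zeta\mapsto x_{(0)}\oti\xi_{(0)}\oti x_{(1)}\xi_{(1)}\zeta,\qquad\zeta\in L^2(\G).
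\]
It implements an action $\al$ on $P$ which extends the given actions on $L_D$ and $\tM_2$. The unitaries $x\oti\xi\mapsto e^{s/2}\theta_s(x)\oti\theta_s(\xi)$ extend $\theta$ in the same way. Let $\mathcal P$ be the algebra of joint fixed points. Then $e\mathcal Pe=N_2$.

\textbf{Step B.} We show that $A_1$ commutes with $\mathcal P$ and that $Z(\mathcal P)=Z(N_1)$.

Let $(s_i)$ and $(t_i)$ be the $\pi$-multiplets of isometries in $M_1$ and $M_2$. Put $w_\pi=\sum_js_jet_j^*\in\mathcal Pe$. Since $\La$ preserves $\ga$, for $a\in A_1$ we have
\[
aw_\pi=\sum_{i,j}s_i\ga^\pi_{ij}(a)et_j^*=\sum_{i,j}s_ie\,t_i^*\La(a)t_jt_j^*=w_\pi\La(a).
\]
Let $\mathcal W$ be the set of all $xw_\pi$ with $x\in N_D$. The ranges of its elements span $H$, because $xw_\pi t_i=xs_ie$. In particular, $e$ has central support $1$ in $\mathcal P$.

Let $y\in\mathcal P$ and $w,w'\in\mathcal W$. Then $w'^*yw\in N_2$, and hence $w'^*[a,y]w=[\La(a),w'^*yw]=0$. Therefore $[a,y]=0$. It follows that $Z(N_1)\subset Z(\mathcal P)$. Equality holds because $Z(N_1)e=Z(N_2)=Z(\mathcal P)e$.

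\textbf{Step C.} Take $q_n\in\mathcal P$ from Theorem \ref{Folner}. It commutes with $N_1$, so it is properly infinite in $\mathcal P$. It has central support $1$, by Step B and the equality $(\hE\oti\Tr_D)(q_n)=1$. The projection $e$ has the same two properties. So there is $W_n\in\mathcal P$ with $W_n^*W_n=e$ and $W_nW_n^*=q_n$. Put
\[
T_n(x)=W_n^*xW_n\in\tM_2\qquad\text{for }x\in\tM_1 .
\]
This map is equivariant. It is multiplicative on $\tN_1$ because $q_n$ commutes with $\tN_1$. By Step B, $T_n(a)=ae=\La(a)$ for $a\in A_1$. For $x\ge0$ we have $\tau(T_n(x))=\Tr(x^{1/2}q_nx^{1/2})=\tau(x)$. Finally, for $x\in\tM_1\cap L^2(\tM_1)$,
\[
\|T_n(x)\|_2=\|q_nxq_n\|_2\ge\|xq_n\|_2-\|[q_n,x]\|_2\to\|x\|_2 .\qedhere
\]
\end{proof}

\section{Uniqueness of almost multiplicative maps}

Let $S$ be a finite set of vectors. We say that $T$ is \emph{$(S,\de)$-isometric} if $\|T(\xi)\|_2>\|\xi\|_2-\de$ for all $\xi\in S$.

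\begin{thm}\label{unique}
Let $S\subset L^2(\tM)$ be finite and $\vep>0$. There are a finite set $S'\subset L^2(\tM)$ and $\de'>0$ with the following property. For every $(S',\de')$-isometric $\id$-map $T$ there is $u\in U(N)$ such that $\|uT(\xi)u^*-\xi\|_2<\vep$ for all $\xi\in S$.
\end{thm}
\begin{proof}
We may assume that $S$ consists of unit vectors in $f_0\tM f_0$, where $f_0\in\tN$ is a projection of finite trace. Suppose that the assertion fails. Then there are $\id$-maps $T_n$, with $\|T_n(\xi)\|_2\to\|\xi\|_2$ for all $\xi$, none of which admits such a unitary $u$. By Lemma \ref{appinner} we may perturb each $T_n$ so that $T_n\to\id$ strongly on $L^2(\tN)$. Since $T_n$ fixes $A$, we get $T_n\to\id$ on $L^2(B)$. Hence $T_n(c)\to c$ strongly$*$ for all $c\in B$.

\textbf{Step A.} We pass to the Ocneanu ultrapower $\tM^\omega$ along a free ultrafilter \cite{Oc}. Composing $\tau$ with the expectation onto $\tM$ gives a semifinite trace on $\tM^\omega$.

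Let $x\in\tM$, and let $f,f'\in\tN$ be projections of finite trace. Since $T_n(f)\to f$ and $T_n(f')\to f'$ in $\|\cdot\|_2$, we have
\[
\limsup_n\|(1-f')T_n(x)f\|_2\le\|(1-f')xf\|_2 .
\]
The right side tends to $0$ as $f'\to1$. Together with the same estimate for $x^*$, this shows that $(T_n(x))_n$ defines an element $T(x)\in\tM^\omega$. Applying \eqref{mult} with $yf$ in place of $y$, we see that $T$ is a $*$-homomorphism. It is the identity on $B$. It preserves the trace on each $f\tM f$, so it is normal.

\textbf{Step B.} We choose an almost central element of finite form.

Put $\de=\de(\#S,\vep)$ as in Lemma \ref{unitary}. By Proposition \ref{Reiter} and \eqref{iso}, there is $j$ with $\Re\langle k_jx,xk_j\rangle>1-\de$ for all $x\in S$. Put $k=k_jp_m$, with $p_m$ as in Lemma \ref{ideal}. Since $\hE$ is tracial on $Q$, we have
\[
\hE(|k_j-k|^2)=\hE(|k_j-k^*|^2)=\hE(k_j(1-p_m)k_j),
\]
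and this tends to $0$ strongly as $m\to\infty$. So for large $m$,
\begin{equation}\label{k}
\hE(k^*k)=\hE(kk^*)\le1,\qquad\Re\langle kx,xk\rangle>1-\de\quad\text{for }x\in S .
\end{equation}
By Lemma \ref{ideal}, $k=\sum_ra_reb_r$ is a finite sum, where $r=(\pi,i)$, $a_r=d_\pi^{-1}s_i^{\pi*}c_\pi$ and $b_r=s_i^\pi$.

\textbf{Step C.} We construct approximate intertwiners.

For $z\in U(N)$ put $w_{z,n}=\sum_rT_n(a_r)zb_r$. This element is fixed by $\theta$. It is also fixed by $\al$, because $T_n$ is equivariant and $\bar\pi$ is unitary. So $w_{z,n}\in N$. The sequence $(w_{z,n})_n$ represents $w_z=\sum_rT(a_r)zb_r$, whose norm is bounded independently of $z$.

Take $\mu_l$ from Proposition \ref{average}, and recall that $T(z)=z$. For $y\in\tM$ we have the following strong limits as $l\to\infty$:
\begin{align}
\sum_z\mu_l(z)w_z^*T(y)w_z
&=\sum_{r,r'}b_{r'}^*\,T\Big(\sum_z\mu_l(z)z^*a_{r'}^*ya_rz\Big)b_r\notag\\
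&\to\sum_{r,r'}b_{r'}^*E_B(a_{r'}^*ya_r)b_r=\hE(k^*yk),\label{lim1}\\
\sum_z\mu_l(z)w_zw_z^*
&\to\sum_{r,r'}T(a_r)E_B(b_rb_{r'}^*)T(a_{r'}^*)=T(\hE(kk^*)).\label{lim2}
\end{align}
The sesquilinear forms $\Omega_l(\xi,\eta)=\sum_z\mu_l(z)\langle w_z\xi,\eta w_z\rangle$ on $L^2(\tM^\omega)$ are uniformly bounded. For $x\in S$, \eqref{lim1} gives
\[
\Omega_l(x,T(x))\to\tau(\hE(k^*x^*k)x)=\langle kx,xk\rangle .
\]

\textbf{Step D.} We normalize the intertwiners.

Let $g(t)=\min(1,t^{-1/2})$. Put
\[
g_l=g\Big(\sum_z\mu_l(z)w_z^*w_z\Big),\qquad g_l'=g\Big(\sum_z\mu_l(z)w_zw_z^*\Big).
\]
By \eqref{k}, \eqref{lim1} and \eqref{lim2}, both tend to $1$ strongly. The operators $y_z=\mu_l(z)^{1/2}g_l'w_zg_l$ satisfy
\[
\sum_z\langle y_zx,T(x)y_z\rangle=\Omega_l(g_lxg_l,\,g_l'T(x)g_l')\to\langle kx,xk\rangle .
\]
Fix $l$ so that the real part of the left side exceeds $1-\de$ for all $x\in S$.

Define $y_{z,n}\in N$ from $w_{z,n}$ by the same formulas. Then $(y_{z,n})_n$ represents $y_z$. Since $tg(t)^2\le1$, we have $\sum_zy_{z,n}^*y_{z,n}\le1$ and $\sum_zy_{z,n}y_{z,n}^*\le1$. For $n$ in a member of $\omega$,
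\[
\Re\sum_z\tau(y_{z,n}^*T_n(x)^*y_{z,n}x)>1-\de\qquad\text{for all }x\in S .
\]
Apply Lemma \ref{unitary} to the $N$-bimodule $L^2(\tM)$. It gives $u\in U(N)$ with $\|ux-T_n(x)u\|_2<\vep$ for all $x\in S$. This contradicts the choice of $T_n$.
\end{proof}

\section{Main theorem}

\subsection{Intertwining argument}

\begin{thm}\label{stable}
Let $\al_1$ and $\al_2$ be stable actions of $\G$ on injective von Neumann algebras $M_1$ and $M_2$. Let $\La\colon\Inv_0(\al_1)\to\Inv_0(\al_2)$ be an isomorphism. Then there is an equivariant isomorphism $M_1\to M_2$ whose canonical extension equals $\La$ on $A_1$.
\end{thm}
\begin{proof}
Read the indices of $M_n$ modulo $2$, and fix dense sequences in $L^2(\tM_1)$ and $L^2(\tM_2)$. We construct finite sets $S_n\subset L^2(\tM_n)$ and maps $T_n\colon\tM_n\to\tM_{n+1}$. The map $T_n$ is a $\La$-map for odd $n$ and a $\La^{-1}$-map for even $n$. Let $(S_n',\de_n')$ be given by Theorem \ref{unique} for $(S_n,2^{-n})$. We require that
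\begin{enumerate}
\item $S_n$ contains $S_{n-2}$, $T_{n-1}(S_{n-1})$ and the first $n$ terms of the dense sequence,
\item $T_n$ is $(S_n',\de_n')$-isometric,
\item $\|T_{n+1}T_n(\xi)-\xi\|_2<2^{-n}$ for $\xi\in S_n$.
\end{enumerate}

Start with $S_{-1}=S_0=\emptyset$. Choose $S_1$ by (1), and $T_1$ by Theorem \ref{exist}. Given $T_n$, choose $S_{n+1}$ by (1). By Theorem \ref{exist} there is $T_{n+1}$ satisfying (2) such that $T_{n+1}T_n$ is still $(S_n',\de_n')$-isometric. By Theorem \ref{unique} we obtain (3) after replacing $T_{n+1}$ with some $\Ad u\circ T_{n+1}$. This does not affect (2).

For $\xi\in S_n$, comparison with $T_{n+2}T_{n+1}T_n(\xi)$ gives
\[
\|T_{n+2}(\xi)-T_n(\xi)\|_2<2^{-n}+2^{-n-1}.
\]
So $T_{2n+1}$ and $T_{2n}$ converge strongly on the $L^2$-spaces. By (3) the limits are mutually inverse contractions, hence unitaries. They preserve bounded elements and adjoints, and they preserve products by \eqref{mult}. Thus the first limit defines a trace preserving isomorphism $\Theta\colon\tM_1\to\tM_2$.

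By \eqref{mult} again, $T_{2n+1}(x)\Theta(y)\to\Theta(xy)$ in $\|\cdot\|_2$ for $x\in\tM_1$ and $y\in\tM_1\cap L^2(\tM_1)$. So $T_{2n+1}(x)\to\Theta(x)$ strongly. Hence $\Theta$ commutes with $\theta$, takes $\pi$-multiplets to $\pi$-multiplets, and equals $\La$ on $A_1$. Its restriction to $M_1$ is the desired isomorphism.
\end{proof}

\subsection{Classification of actions}

\begin{thm}[Main theorem]\label{main}
Let $\G$ be a compact Kac algebra. Let $\al_1$ and $\al_2$ be actions of $\G$ on injective von Neumann algebras with separable preduals. Then $\al_1$ and $\al_2$ are conjugate if and only if $\Inv(\al_1)\cong\Inv(\al_2)$. Moreover, every isomorphism of invariants is induced by a conjugacy of the stabilizations which preserves $p_0$, and hence restricts to a conjugacy of $\al_1$ with $\al_2$.
\end{thm}
\begin{proof}
A conjugacy clearly induces an isomorphism of invariants. Conversely, let $\La$ be such an isomorphism. Theorem \ref{stable} gives a conjugacy $\Theta$ from $\al_1^{\rm st}$ to $\al_2^{\rm st}$ which induces $\La$. Since $\La$ preserves $\nu_{p_0}$, we have $\nu_{\Theta(p_0)}=\nu_{p_0}$. So $\Theta(p_0)$ and $p_0$ are equivalent in the fixed point algebra of $\al_2^{\rm st}$. Their complements are both equivalent to $1$, because the trivial representation has infinite multiplicity in $V$. Hence $u\Theta(p_0)u^*=p_0$ for some fixed unitary $u$. The conjugacy $\Ad u\circ\Theta$ still induces $\La$.
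\end{proof}

\begin{rem}
For a minimal action on $\sR_0$, the stabilized inclusion $N\subset M$ is an irreducible inclusion of II$_\infty$ factors with a trace preserving expectation. So $A=L^\infty(\R)$ is central in $\tM$, the flow $\theta$ is the translation, and $\al$, $\ga$, $\sigma$ are trivial. The weights are $\nu_{\rm I}=0$ and an exponential measure $\nu_{p_0}$. None of this depends on the action. Thus the main theorem of \cite{MT1} is a special case of Theorem \ref{main}.
\end{rem}

If $\hG$ is amenable, then its crossed products with injective algebras are injective. Two actions of $\hG$ are cocycle conjugate exactly when their dual actions are conjugate. So Theorem \ref{main} also classifies all actions of an amenable $\hG$ on injective von Neumann algebras. For factors the result takes the following form. Here \emph{strong} cocycle conjugacy means that the conjugating automorphism is approximately inner.

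\begin{cor}\label{discrete}
Let $\beta_1$ and $\beta_2$ be arbitrary actions of an amenable discrete Kac algebra $\hG$ on an injective factor $N$. Put $M_k=N\rtimes_{\beta_k}\hG$. Equip $\tN'\cap\tM_k$ with the dual action, the flow $\theta$, and the maps $\ga^\pi(a)=\lambda_\pi^*(a\oti1)\lambda_\pi$, where $\lambda_\pi$ are the implementing unitaries. Then $\beta_1$ and $\beta_2$ are strongly cocycle conjugate if and only if there is an isomorphism $\tN'\cap\tM_1\to\tN'\cap\tM_2$ which preserves these three structures and is the identity on $Z(\tN)$.
\end{cor}
\begin{proof}
By duality, the fixed point algebra of the stabilized dual action is the factor $B(K)\oti N$. So reduction by $p_0$ identifies its algebra $A$ with $N'\cap\tM_k$, and $\ga$ becomes the stated map. By Proposition \ref{sigma}, $\sigma$ is trivial and $A=\tN'\cap\tM_k$. The two weights on $Z(\tN)$ depend only on $N$. Now apply Theorem \ref{main}, and recall from \cite{KST} that an automorphism of $N$ is approximately inner if and only if it acts trivially on $Z(\tN)$.
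\end{proof}

\subsection{Model actions}
We recall some terminology from \cite{NY}. A \emph{Yetter--Drinfeld algebra} is a von Neumann algebra $A$ with an action $\al$ and normal unital $*$-homomorphisms $\ga^\pi\colon A\to A\oti M_{d_\pi}(\C)$. These are natural in $\pi$, equal to the identity for the trivial representation, and satisfy
\begin{gather*}
\ga^{\pi\oti\pi'}_{ik,jl}=\ga^{\pi'}_{kl}\circ\ga^\pi_{ij},\\
\al(\ga^\pi_{ij}(a))=\sum_{k,l}(1\oti v_{ki}^*)(\ga^\pi_{kl}\oti\id)(\al(a))(1\oti v_{lj}).
\end{gather*}
It is \emph{braided commutative} if $ab_j=\sum_ib_i\ga^\pi_{ij}(a)$ for all $a\in A$ and all $\pi$-multiplets $(b_j)$ in $A$.

\begin{thm}\label{range}
Suppose that $\hG$ is amenable. A system $(A,\al,\ga,\theta,\id,0)$ is the invariant of a stable action on an injective von Neumann algebra if and only if
\begin{enumerate}
\item $(A,\al,\ga)$ is a braided commutative Yetter--Drinfeld algebra, and $\theta$ is a flow commuting with $\al$ and $\ga$,
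\item $A$ is injective, and $E(aa')=E(a'a)$ for all $a,a'\in A$.
\end{enumerate}
\end{thm}
\begin{proof}
Consider any stable action with $\sigma=\id$, so that $A$ commutes with $\tN$. The Yetter--Drinfeld relations follow from $\ga^\pi_{ij}(a)=s_i^*as_j$. Braided commutativity holds because $b_j=ys_j$ with $y\in\tN$. We have $\tau(xaa')=\tau(xa'a)$ for integrable $x\in\tN$, so $E$ is tracial on $A$. Finally, $A$ is injective, being the relative commutant of an injective subalgebra in an injective algebra.

Conversely, assume (1) and (2). Since $\hG$ is amenable, there is a stable action $\al_0$ on an injective factor $M_0$ with $N_0'\cap M_0=\C$ \cite{Va1}. We form the braided tensor product of $M_0$ and $A$, as in \cite{Va2}.

Let $C$ be the crossed product of $A$ by $\ga$. It is injective, and it is generated by $A$ and $L^\infty(\G)$ with the relations $av_{ij}=\sum_kv_{ik}\ga^\pi_{kj}(a)$. Put
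\[
P=\al_0(M_0)\vee(1\oti A)\subset M_0\oti C,
\]
and regard $M_0$ and $A$ as subalgebras of $P$. For multiplets in $M_0$ we have $am_j=\sum_im_i\ga^\pi_{ij}(a)$.

Take invariant faithful normal states $\vph_0$ on $M_0$ and $\chi$ on $A$. Let $\psi$ be the product of $\vph_0$ with the dual state of $\chi$. Its modular group preserves $N_0$ and $A$. It multiplies $(s_i)$ on the left by unitaries of $N_0$, and $(v_{ij})$ on the right by matrices over $A$. So it preserves $P$. Hence $P$ is the range of an expectation, and is injective.

By the Yetter--Drinfeld relations, $ma\mapsto\al_0(m)\al(a)$ is a $*$-homomorphism on the span of the products of spectral elements. It leaves $\psi(ma)=\vph_0(m)\chi(a)$ invariant, so it extends to an action $\al$ on $P$. This action is stable. The flow of $A$ extends to a flow $\theta^A$ on $P$ which fixes $M_0$ and commutes with $\al$.

On $P$, the map $\al_0\oti\id$ agrees with the dual coaction applied to $C$. Therefore $N_0'\cap P=P\cap(1\oti C)=A$. The algebra $P^\al$ is the closed span of the elements $\sum_jm_jb_j^*$, where $(m_j)$ and $(b_j)$ are $\pi$-multiplets in $M_0$ and $A$. Braided commutativity gives
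\[
a\sum_jm_jb_j^*=\sum_{i,j}m_i\ga^\pi_{ij}(a)b_j^*=\sum_im_ib_i^*a .
\]
So $A=(P^\al)'\cap P$. In particular $\sigma^\psi$ preserves $A$. It is trivial there, since $\chi$ is a trace by (2).

Let $\tM$ be the core of $P\oti\sR_\infty$. Let $\theta$ be the product of its dual flow with the canonical extension of $\theta^A\oti\id$. This flow scales the trace and commutes with $\al$. By Takesaki duality, $\tM$ is the core of the injective algebra $M=\tM^\theta$. As $\al$ preserves the trace, it is the canonical extension of its restriction to $M$. This restriction is stable, because $M\supset M_0\oti\sR_\infty$.

The algebra $\tN=\tM^\al$ is the core of $P^\al\oti\sR_\infty$. It commutes with $A$. It is of type II, so $\nu_{\rm I}=0$. Since $\sR_\infty'\cap\tM=P$, we have $N'\cap\tM\subset N_0'\cap P=A$. Thus $N'\cap\tM=A$, and the induced structures on $A$ are the given ones.
\end{proof}

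\begin{cor}\label{groups}
Let $G$ be a compact metrizable group. The assignment $\al\mapsto(A,\al,\ga,\theta)$ is a bijection between the following two sets:
\begin{enumerate}
\item conjugacy classes of stable actions of $G$ on injective von Neumann algebras whose fixed point algebra has no type I part,
\item isomorphism classes of braided commutative Yetter--Drinfeld algebras with a commuting flow.
\end{enumerate}
\end{cor}
\begin{proof}
By Proposition \ref{sigma}, $\sigma$ is always trivial. If $A$ is braided commutative, then $A^\al$ is central, so $A$ is a direct integral of ergodic actions. By \cite{HLS}, an algebra with an ergodic action of a compact group is injective, and its invariant state is a trace. So condition (2) of Theorem \ref{range} is automatic. Now combine Theorems \ref{stable} and \ref{range}.
\end{proof}

\section{Appendix}

We show that the flow $\sigma$ is trivial in the two cases used above, and we comment on the Kac condition.

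\begin{prop}\label{sigma}
Let $\al$ be a stable action on an injective von Neumann algebra. Suppose either that $\G$ is a compact group, or that $\hG$ is amenable and $N$ is a factor. Then $\sigma=\id$, that is, $A=\tN'\cap\tM$.
\end{prop}
\begin{proof}
Let $\G$ be a group. Put $C=A\vee\{\vph^{it}\}''$ and $C_0=C^\theta\subset M$. By Takesaki duality, $C=C_0\vee\{\vph^{it}\}''$. The algebra $C^\al=Z(\tN)\vee\{\vph^{it}\}''$ is abelian, and $C_0^\al\subset N$ commutes with $A$. So $C_0^\al$ is central in $C_0$. By disintegration and \cite{HLS}, $\vph$ is a trace on $C_0$. Since $C_0$ is $\sigma^\vph$-invariant, $\vph^{it}$ commutes with $C_0$, and hence with $C\supset A$.

In the second case, amenability implies that $\rho_\pi|_N$ has statistical dimension $d_\pi$ \cite[Section 2.7]{NT}. So $\Phi_\pi$ is its standard left inverse. By \eqref{modular}, $\rho_\pi|_{\tN}$ is the canonical extension in the sense of \cite{Iz}. A spectral element of $A$ has the form $\sum_is_i^*y_i$, where $y_i\in\tN$ and $y_ix=\rho_\pi(x)y_i$ for all $x\in N$. We must extend this relation to $x\in\tN$.

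Canonical extension respects direct sums. So we may consider an irreducible summand $\rho$ and a nonzero $y\in\tN$ with $yx=\rho(x)y$ for all $x\in N$. The join of the left supports of all such $y$ lies in $\rho(N)'\cap N$, so it equals $1$. Centralizing sequences of $N$ commute asymptotically with $\tN$, and it follows that $\rho$ is centrally trivial.

By \cite{MT2}, a centrally trivial finite index endomorphism of an injective factor is modular. That is, $\widetilde\rho=\sum_jV_j\cdot V_j^*$ for isometries $V_j\in\tN$ with $\sum_jV_jV_j^*=1$. Then $V_j^*y\in N'\cap\tN=Z(\tN)$. Therefore $yx=\widetilde\rho(x)y$ for all $x\in\tN$.
\end{proof}

\begin{rem}\label{nonKac}
Relative commutant data do not classify actions of non-Kac quantum groups, even when the dual is amenable. Take $SU_q(2)$ with $q+q^{-1}=-4$, and let $\mathbb F_2=\langle g_1,g_2\rangle$. By the universal property of the Temperley--Lieb category, there is a unitary tensor functor from the representations of $SU_q(2)$ to $\mathbb F_2$-graded Hilbert spaces which sends the fundamental representation to $g_1\oplus g_1^{-1}\oplus g_2\oplus g_2^{-1}$.

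Compose this functor with an outer action $\beta$ of $\mathbb F_2$ on $\sR_0$, amplified to $N=\sR_{0,1}$. The crossed product $M_\beta$ carries a stable action of $SU_q(2)$ with fixed point algebra $N$. It is injective, because the dual of $SU_q(2)$ is amenable. Since $\beta$ is outer and trace preserving, the algebra $N'\cap M_\beta$, its Yetter--Drinfeld structure and the modular data do not depend on $\beta$.

On the other hand, the action determines the subgroup $\beta(\mathbb F_2)$ of $\operatorname{Out}(N)$ up to conjugacy, through the irreducible summands of the $\rho_\pi$. By \cite{Jo2}, this subgroup fixes no nontrivial central sequence when $\beta$ is the Bernoulli shift. It fixes many when $\beta$ is the tensor product of the Bernoulli shift with $\id_{\sR_0}$. So the two resulting actions of $SU_q(2)$ are not conjugate.
\end{rem}

\end{document}
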